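\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf proof :} }{\hfill$\square$\par\vspace{2mm}}

\newcommand{\red}{\mathrel{\searrow\!\!^{s}}}
\newcommand{\expa}{\mathrel{{}^{s}\!\!\nearrow}}
\newcommand{\bl}{\,\cdot\,}

\begin{document}

\title{Non-evasive vertex-transitive flag complexes\\ and s-collapsible Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is s-collapsible if it can be reduced to a point by deleting, one after the other, vertices whose open neighborhood is dismantlable; its flag complex is then non-evasive. We construct a Cayley graph which is s-collapsible and not complete (Theorem \ref{main}). This disproves the evasiveness conjecture for graphs of Fieux and Jouve, that is, the case of flag complexes of the generalized Aanderaa--Karp--Rosenberg conjecture. The result is optimal in the hierarchy of dismantlings, since dismantlable vertex-transitive graphs are complete. More generally, every graph with a contractible flag complex is an s-collapse of an s-collapsible Cayley graph (Theorem \ref{universal}). We end with consequences for Boolean functions and a question.
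\end{abstract}

\vspace{3mm}
\noindent{\large\bf Introduction}
\vspace{2mm}

A simplicial complex on $n$ vertices is \emph{non-evasive} if one can decide whether an unknown set of vertices is a simplex with fewer than $n$ questions of the form ``is this vertex in the set?''. The \emph{evasiveness conjecture} (\cite{rv},\cite{kss}) asserts that a non-evasive complex with a vertex-transitive automorphism group is a simplex. It generalizes the Aanderaa--Karp--Rosenberg conjecture on monotone graph properties, and it holds when $n$ is a prime power (\cite{rv}). Non-evasive complexes are collapsible, hence contractible. These weaker properties do not force a vertex-transitive complex to be a simplex, as follows from examples of Oliver and Lutz (\cite{lutz}; see also \cite[\S 6]{bm}).

For flag complexes, the problem is one about graphs. With evasiveness among their motivations, Boulet, Fieux and Jouve (\cite{bfj}) introduced s-dismantlable vertices and proved that their deletion and addition generate the simple-homotopy equivalence of flag complexes. Following Barmak and Minian (\cite{bm}), Fieux and Jouve (\cite{fj}) then arranged the graphs with a non-evasive flag complex in a strictly increasing hierarchy $D_0\subset D_1\subset D_2\subset\cdots$. The class $D_0$ consists of the dismantlable graphs and $D_1$ of the s-collapsible graphs. Their \emph{evasiveness conjecture for graphs} (\cite{fjnote}, \cite[Conjecture 1]{fj}) says that a vertex-transitive graph lying in some $D_k$ is complete. This is true for $D_0$ (\cite[Corollary 6.4]{bm}). We shall prove that it is false for $D_1$.

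The difficulty proper to flag complexes is that simplices cannot be added freely. A new edge brings with it all the cliques of the common neighborhood of its ends, and its translates under a transitive group span further cliques together. Our key notion is that of a \emph{marked graph}. It provides a large invariant family of optional edges, any subset of which can be added without changing the s-homotopy type.

In Section \ref{sec_collapse}, we show how a simplicial collapse inside the neighborhood of a vertex can be simulated by s-deletions of copies of this vertex.

In Section \ref{sec_seed}, we construct a vertex-transitive graph $X$ with a collapsible flag complex. We use the classical action of $A_5$ on the $2$-skeleton of the Poincar\'e sphere, which also underlies the examples of Oliver and Lutz.

In Section \ref{sec_marked}, we define marked graphs over $X$ and prove that every full marked graph is an s-collapse of a vertex-transitive graph. After this, symmetry plays no further role, and in Section \ref{sec_reduction} we construct a full marked graph which is s-collapsible.

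Section \ref{sec_main} contains the main theorems. It also shows that the evasiveness conjecture fails by a constant factor for formulas in disjunctive normal form of width two, and by a power of $n$ for primitive permutation groups. Our examples are very large, and they do not decide the original conjecture on graph properties.

\medskip
\noindent{\bf Definitions, notations}
\medskip

Graphs are finite and simple, and a set of vertices is identified with the subgraph it induces. We write $x\sim y$ if $x$ and $y$ are adjacent, and $x\approx y$ if they are adjacent or equal. We put $N(x)=\{y: y\sim x\}$ and $N[x]=\{y:y\approx x\}$. A graph is a \emph{cone on $x$} if it equals $N[x]$. A vertex $x$ is \emph{dominated} by $y\neq x$ if $N[x]\subseteq N[y]$; this remains true in every induced subgraph containing $x$ and $y$. We say that $G$ \emph{dismantles onto} $H$ if $H$ results from a (possibly empty) sequence of deletions of dominated vertices. A graph is \emph{dismantlable} if it dismantles onto the one-vertex graph $pt$. Cones are dismantlable.

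As in \cite{bfj}, a vertex $x$ is \emph{s-dismantlable} if $N(x)$ is dismantlable; dominated vertices are examples. We write $G\red H$, or $H\expa G$, and say that $G$ \emph{s-collapses} onto $H$, if $H$ results from $G$ by successive deletions of s-dismantlable vertices. The graph $G$ is \emph{s-collapsible} if $G\red pt$.

The \emph{join} $G*H$ is the disjoint union of $G$ and $H$ with all edges between them. The \emph{strong product} $G\boxtimes H$ has vertex set $V(G)\times V(H)$, with $(g,h)\approx(g',h')$ if $g\approx g'$ and $h\approx h'$. If $K_n$ is the complete graph, $G\boxtimes K_n$ dismantles onto a copy of $G$.

A \emph{clique} is a possibly empty set of pairwise adjacent vertices. The nonempty cliques of $G$ are the simplices of its \emph{flag complex} $\Delta(G)$. An \emph{elementary collapse} $(\tau,\sigma)$ of a simplicial or polytopal complex removes two nonempty faces $\tau\subset\sigma$, where $\sigma$ is the only face strictly containing $\tau$. A complex is \emph{collapsible} if such steps reduce it to a vertex. By \cite[Proposition 2.3]{bfj}, if $G\red H$ then $\Delta(G)$ collapses onto $\Delta(H)$.

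A complex is non-evasive if, and only if, it is a point or has a vertex whose link and deletion are non-evasive (\cite{kss}). Cones are non-evasive, and the link of $x$ in $\Delta(G)$ is $\Delta(N(x))$. Hence dismantlable graphs, and then s-collapsible graphs, have non-evasive flag complexes.

\section{s-collapses and simplicial collapses}\label{sec_collapse}

\subsection{Deletion of edges at a vertex}

The deletion of a suitable edge can be traded for the addition of a vertex and the deletion of another (\cite[Lemma 3.4]{cyy}, \cite[Lemma 1.6]{bfj}). We extend this idea to a whole simplicial collapse.

\begin{definition}
Let $v$ be a vertex of $G$, let $u_0\in U\subseteq N(v)$ and $F=N(v)\setminus U$. For a clique $\tau$ of $U$, let $F_\tau$ be the set of vertices of $F$ adjacent to all vertices of $\tau$. We say that $U$ \emph{shrinks to $u_0$ at $v$} if $\Delta(U)$ can be reduced to $u_0$ by elementary collapses $(\tau,\sigma)$ for each of which $F_\tau$ dismantles onto $F_\sigma$ (this includes the case $F_\tau=F_\sigma=\emptyset$).
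\end{definition}

\begin{lemma}\label{shrink}
Suppose that $U$ shrinks to $u_0$ at $v$, and let $G'$ be obtained from $G$ by deleting the edges $vu$ for $u\in U\setminus\{u_0\}$. One can add to $G$ a clique of new vertices, each with a neighborhood in $G$ of the form $\{v\}\cup F\cup U'$ with $U'\subseteq U$, so that the resulting graph s-collapses onto a copy of $G'$. This copy consists of $G\setminus v$ and one new vertex, which takes the place of $v$.
\end{lemma}

\begin{proof}
For a clique $\rho$ of $U$, put $U[\rho]=\{u\in U: u\approx y \text{ for all } y\in\rho\}$. For each $\rho$, the empty clique included, we take two vertices $a_\rho$ and $b_\rho$, whose neighborhoods in $G\setminus v$ are $F\cup\rho$ and $F\cup U[\rho]$ respectively. All these vertices are pairwise adjacent. We take $b_\emptyset=v$, and the others are new.

First step: we delete the vertices $b_\rho$ by increasing $|\rho|$. In $N(b_\rho)$, each $y\in U[\rho]\setminus\rho$ is dominated by $b_{\rho\cup\{y\}}$, which is still present. Without these vertices $y$, the graph $N(b_\rho)$ is a cone on $a_\rho$. So $b_\rho$ is s-dismantlable.

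Second step: we follow the collapse of $\Delta(U)$. Suppose that the remaining $a_\rho$ are those with $\rho\in K\cup\{\emptyset\}$, and that the next elementary collapse $(\tau,\sigma)$, with $\sigma=\tau\cup\{c\}$, turns the complex $K$ into $L$. No simplex of $L$ contains $\tau$, and every subset of $\sigma$ not containing $\tau$ lies in $L\cup\{\emptyset\}$. We delete $a_\tau$, which is dominated by $a_\sigma$. Now
$$N(a_\sigma)=F\cup\sigma\cup\{a_\rho:\rho\in L\cup\{\emptyset\}\},$$
and we dismantle this graph as follows.
\begin{itemize}
\item If $w\in F\setminus F_\tau$, then $\rho=N(w)\cap\sigma$ does not contain $\tau$. So $a_\rho$ is present and dominates $w$. We delete all these $w$.
\item We dismantle $F_\tau$ onto $F_\sigma$. Each domination used holds in the whole of the remaining graph. Indeed, the neighbors outside $F_\tau$ of a vertex of $F_\tau\setminus F_\sigma$ are the vertices of $\tau$ and the $a_\rho$, and these are adjacent to all of $F_\tau$.
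\item If $c\notin\rho$, then $a_\rho$ is dominated by $a_{(\rho\cap\sigma)\cup\{c\}}$, which is present since $\tau\not\subseteq\rho$. We delete all these $a_\rho$.
\end{itemize}
What remains is a cone on $c$. So $a_\sigma$ is s-dismantlable, and we delete it.

At the end, only $a_\emptyset$ and $a_{\{u_0\}}$ are left. We delete the first, which is dominated by the second.
\end{proof}

\subsection{Strong products}

\begin{lemma}\label{product}
If $G\red H$, then $G\boxtimes L\red H\boxtimes L$ for every graph $L$.
\end{lemma}

\begin{proof}
We may assume that $H=G\setminus g$ with $g$ s-dismantlable. We delete the vertices $(g,l)$ in any order. When its turn comes, $(g,l)$ has the neighborhood $(N(g)\times N[l])\cup(\{g\}\times L')$ for some $L'\subseteq N(l)$. In this graph, $(h,l')$ is dominated by $(h,l)$ for $h\in N(g)$ and $l'\in N(l)$. After these deletions we have the join $N(g)*L'$, which dismantles onto a cone because $N(g)$ is dismantlable.
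\end{proof}

We shall use the following theorem of Adiprasito and Benedetti (\cite{ab}), which strengthens results of Dierker and Lickorish: \emph{if $K$ is a finite contractible simplicial complex, then the polytopal complex $K\times[0,1]^q$ is collapsible for some $q\geq0$.} No subdivision is involved: the faces are the products of a simplex of $K$ and a face of the cube.

\begin{lemma}\label{multiple}
If $\Delta(G)$ is contractible, then $\Delta(G\boxtimes K_n)$ is collapsible for some $n$.
\end{lemma}

\begin{proof}
Choose $q$ such that $P=\Delta(G)\times[0,1]^q$ is collapsible. Put $n=2^q$ and identify the vertices of $P$ with those of $G\boxtimes K_n$. A nonempty set of vertices is a clique if, and only if, it lies in a face of $P$. The smallest such face, its \emph{carrier}, is the product of the simplices spanned by its $q+1$ projections. For a subcomplex $P'$ of $P$, let $K(P')$ be the complex of cliques with carrier in $P'$. It suffices to show that an elementary collapse $(\tau,\sigma)$ from $P'$ to $P''$ yields a collapse of $K(P')$ onto $K(P'')$.

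As $\tau$ is a facet of the product of simplices $\sigma$, their vertex sets can be written $(A\setminus\{a\})\times B$ and $A\times B$. Here $A$ is one of the factors, $|A|\geq2$, and $B$ is the product of the other factors. We must remove the cliques $S$ with carrier $\tau$ or $\sigma$. For such a clique, the set $S_0$ of its vertices lying in $\tau$ is nonempty. For each possible $S_0$, choose $(y,z)\in S_0$ and put $e(S_0)=(a,z)$. Adding or removing $e=e(S_0)$ changes neither $S_0$ nor the property of having carrier $\tau$ or $\sigma$. So the cliques to be removed fall into pairs $(S,S\cup\{e\})$ with $e\notin S$.

We remove these pairs by decreasing $|S_0|$ and, for equal $|S_0|$, by decreasing $|S|$. Let $S\cup\{x\}\in K(P')$ with $x\notin S\cup\{e\}$. Its carrier contains $\tau$, so it is $\tau$ or $\sigma$. Either $x$ lies in $\tau$, or $S\cup\{x\}$ is the smaller member of a pair with the same $S_0$. In both cases it is removed before $S$. So each removal is an elementary collapse.
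\end{proof}

\begin{proposition}\label{cone}
If $\Delta(G)$ is contractible, there is a nonempty graph $H$ such that the cone $pt*H$ s-collapses onto $G$.
\end{proposition}

\begin{proof}
Let $U=G\boxtimes K_n$ with $\Delta(U)$ collapsible. Apply Lemma \ref{shrink} to the graph $\{v\}*U$, with $F=\emptyset$. The enlarged graph is still a cone on $v$. It s-collapses onto $U$ with one pendant vertex, and this graph dismantles onto $G$.
\end{proof}

\section{A vertex-transitive graph with collapsible flag complex}\label{sec_seed}

\subsection{A graph with sixty vertices}

Call a word $i_1i_2i_3i_4i_5$ \emph{even} if it is an even permutation of $12345$. Rotation and reversal preserve this property, so the even words describe six $5$-cycles of the complete graph on $\{1,\ldots,5\}$:
$$12345,\quad 12453,\quad 12534,\quad 13254,\quad 13425,\quad 14235.$$
Let $Z$ be the regular cell complex obtained by attaching a pentagon along each of them. It is the $2$-skeleton of the Poincar\'e sphere, on which $A_5$ acts without fixed points (see \cite{fr},\cite{lutz}). Three distinct letters begin exactly one even word. So each path with two edges lies in exactly one pentagon, and each edge lies in three.

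We recall why $Z$ is acyclic over $\mathbb Z$. After contraction of the edges at the vertex $1$, the group $H_1(Z)$ is generated by the edges $[ij]$, $2\leq i<j\leq5$, with the relations
$$\begin{array}{lll}
{}[23]+[34]+[45]=0,& [24]+[45]-[35]=0,& [25]-[35]+[34]=0,\\
-[23]+[25]-[45]=0,& [34]-[24]+[25]=0,& -[24]+[23]+[35]=0.
\end{array}$$
The first and the fourth give $[25]+[34]=0$. Then $[35]$, $[24]$, $[23]$, $[45]$, $[34]$, $[25]$ vanish in turn. So $H_1(Z)=0$, and $H_2(Z)=0$ because $\chi(Z)=1$.

A \emph{chamber} is a triple $(v,e,f)$ of mutually incident cells: a vertex, an edge and a pentagon. Reading $f$ from $v$ along $e$ identifies chambers with even words, so $A_5$ permutes the sixty chambers transitively. Let $Q$ be the graph on the chambers in which two chambers are adjacent if they have a cell in common. It is vertex-transitive.

The graph $Q$ is the clique graph of the $1$-skeleton of the barycentric subdivision of $Z$. Homotopy equivalences like the next one are studied in general in \cite{lnp}; we give a direct proof.

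\begin{lemma}\label{acyclic}
$\Delta(Q)$ is homotopy equivalent to $Z$, hence acyclic.
\end{lemma}

\begin{proof}
Let $K\subseteq\Delta(Q)$ consist of the sets of chambers with a common cell. It is the nerve of the cover of the barycentric subdivision of $Z$ by its triangles, so it is homotopy equivalent to $Z$. We show that $\Delta(Q)$ collapses onto $K$.

Let $S\in\Delta(Q)\setminus K$. If any two members of $S$ differed in only one coordinate, this coordinate would always be the same, and $S$ would be in $K$. So two members share exactly one cell, and some third member does not contain that cell. These three chambers agree pairwise in three different coordinates. They can therefore be written
$$a=(v',e,f),\qquad b=(v,e',f),\qquad c=(v,e,f'),$$
with $v'\neq v$, $e'\neq e$, $f'\neq f$. Then $m=(v,e,f)$ is a chamber, and it is the only triple which agrees with each of $a,b,c$ in at least two coordinates.

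A triple meeting $a$, $b$ and $c$ either agrees with $m$ in at least two coordinates or equals $(v',e',f')$. The latter is not a chamber, since $e$ and $e'$ would have the same ends. So every member of $S$ agrees with $m$ in at least two coordinates. Consequently $m=m(S)$ does not depend on the choice of $a,b,c$, the set $S\cup\{m\}$ is a clique, and $m(S')=m$ for every clique $S'$ containing $a,b,c$.

Thus $\Delta(Q)\setminus K$ is partitioned into pairs $(S,S\cup\{m(S)\})$ with $m(S)\notin S$. We remove them by decreasing $|S|$. These are elementary collapses, since a clique $S\cup\{x\}$ with $x\notin S\cup\{m(S)\}$ is the smaller member of an earlier pair.
\end{proof}

\begin{lemma}\label{prs}
There are vertices $p,r,s$ of $Q$ such that
$$(\ast)\qquad p\not\approx r\qquad\text{and}\qquad s\in N(p)\cap N(r)\subseteq N[s].$$
\end{lemma}

\begin{proof}
Let $p=(v,e,f)$. Let $e'=vv'$ be the other edge of $f$ at $v$, and let $f'\neq f$ be a pentagon containing $e'$. Put $s=(v,e',f)$ and $r=(v',e',f')$. Then $p\not\approx r$, and $s$ is adjacent to both. We have $v'\notin e$, and $e\not\subset f'$ because $f$ is the only pentagon containing $e$ and $e'$. So no chamber containing $e$ meets $r$. A common neighbor of $p$ and $r$ therefore contains $v$ or $f$, and lies in $N[s]$.
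\end{proof}

\subsection{The graph $X$}

\begin{proposition}\label{seed}
There is a vertex-transitive graph $X$ with two vertices $p\not\approx r$ such that:

1. $N[p]\cup\{r\}$ dismantles onto $\{r\}$;

2. $\Delta(X)$ can be reduced to $p$ by elementary collapses $(\tau,\sigma)$ for each of which $\tau\subseteq N[p]$ implies $\sigma\subseteq N[p]$.
\end{proposition}

\begin{proof}
The complex $\Delta(Q*Q)=\Delta(Q)*\Delta(Q)$ is acyclic by Lemma \ref{acyclic}. As a join of connected complexes it is simply connected, so it is contractible. By Lemma \ref{multiple}, some $X_0=(Q*Q)\boxtimes K_n$ has a collapsible flag complex. Put $X=X_0*X_0'$, where $X_0'$ is a copy of $X_0$. This graph is vertex-transitive. The existence of vertices satisfying $(\ast)$ passes from a graph to its join with any graph and to its strong product with $K_n$. So there are $p,r,s\in X_0$ which satisfy $(\ast)$ in $X$.

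1. In $N[p]\cup\{r\}$, the vertices of $N(p)\setminus N(r)$ are dominated by $p$. Their deletion leaves a cone on $s$, which dismantles onto $\{s,r\}$ and then onto $\{r\}$.

2. The cliques not contained in $N[p]$ are the sets $\alpha\cup\beta$, where $\alpha$ is a clique of $X_0$ not contained in $N[p]$ and $\beta$ is a clique of $X_0'$. Fix a collapse of $\Delta(X_0')$ to a vertex $z$. We treat the cliques $\alpha$ by decreasing size. For each of them, we remove the pairs $(\alpha\cup\tau,\alpha\cup\sigma)$, where $(\tau,\sigma)$ runs through the fixed collapse, and then the pair $(\alpha,\alpha\cup\{z\})$. There remains the cone $\Delta(N[p])$, which collapses to $p$.
\end{proof}

The graph $X$ and the vertices $p,r$ are fixed from now on.

\section{Marked graphs}\label{sec_marked}

\subsection{Definitions}

A \emph{label} is a map from a two-element subset of $\{1,2,3\}$, its \emph{support}, to $V(X)$. We write labels in the form $(x,y,\bl)$, $(x,\bl,z)$ or $(\bl,y,z)$. Two labels $\lambda,\mu$ are \emph{compatible} if $\lambda_i\approx\mu_i$ in $X$ for every $i$ lying in both supports.

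\begin{definition}
A \emph{marked graph} is a graph in which each vertex $u$ carries a label, with coordinates denoted by $u_i$, and a \emph{mark}, which is an element of the support of this label, in such a way that:
\begin{itemize}
\item[(M1)] two distinct vertices with compatible labels are adjacent;
\item[(M2)] two adjacent vertices with incompatible labels have the same mark and different supports.
\end{itemize}
The edges in (M2) are called \emph{optional}. A marked graph is \emph{full} if every label is carried by at least one vertex.
\end{definition}

Several vertices may carry the same label. Induced subgraphs of marked graphs are marked graphs. The supports of the ends of an optional edge have only the mark in common, so:
$$(\dagger)\qquad\text{if $u\sim w$, and $i$ is in both supports and is not the mark of $u$, then $u_i\approx w_i$.}$$
Let $uv$ be an optional edge, where $u$ has support $\{i,j\}$ and $v$ has support $\{i,k\}$. The label \emph{opposite} to $uv$ is the one with support $\{j,k\}$ and coordinates $u_j$ and $v_k$.

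\subsection{Properties}

\begin{lemma}\label{opposite}
Let $uv$ be an optional edge of a marked graph, and let $c$ be a vertex carrying the opposite label. Then $c$ is joined to $u$ by a non-optional edge, and $c$ dominates $v$ in $N(u)$.
\end{lemma}

\begin{proof}
The vertex $c$ differs from $u$ and $v$ by its support, and it is compatible with both. Let $w$ be a common neighbor of $u$ and $v$. By $(\dagger)$, we have $w_j\approx u_j=c_j$ if $w_j$ is defined, and $w_k\approx v_k=c_k$ if $w_k$ is defined. So $w\approx c$ by (M1).
\end{proof}

\begin{proposition}\label{onto}
A marked graph s-collapses onto each of its full induced subgraphs.
\end{proposition}

\begin{proof}
Let $M$ be a full induced subgraph of a marked graph $Y$. By induction, it is enough to show that any $u\in Y\setminus M$ is s-dismantlable in $Y$. By Lemma \ref{opposite}, $N(u)$ dismantles onto the set of neighbors of $u$ which are compatible with $u$. This set is a cone on any vertex of $M$ with the same label as $u$.
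\end{proof}

The next construction adapts the valuation functions with which Hubi\v{c}ka, Kone\v{c}n\'y and Ne\v{s}et\v{r}il (\cite{hkn}) prove Hrushovski's theorem on partial automorphisms of graphs.

\begin{proposition}\label{transitive}
Every marked graph $M$ is an induced subgraph, with the same labels and marks, of a marked graph $Y$ which is vertex-transitive as a graph.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of triples $(\lambda,i,t)$, where $\lambda$ is a label, $i$ is a mark in its support and $1\leq t\leq|V(M)|$. We identify $V(M)$ with a subset of $\Omega$, respecting labels and marks. Call a pair of elements of $\Omega$ \emph{admissible} if they have incompatible labels, the same mark and different supports. Let $\Gamma$ be the group of permutations of $\Omega$ generated by the automorphisms of $X$ acting on one coordinate, the permutations of $\{1,2,3\}$ and the permutations of the index $t$. It is transitive, and it preserves compatibility and admissibility.

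The vertices of $Y$ are the pairs $(\omega,\chi)$ with $\omega\in\Omega$ and $\chi:\Omega\to\mathbb Z/2$, with the label and the mark of $\omega$. Two distinct vertices $(\omega,\chi)$ and $(\omega',\chi')$ are adjacent if their labels are compatible, or if $\{\omega,\omega'\}$ is admissible and
$$\chi(\omega')+\chi'(\omega)=1.$$
This is a marked graph. Each $\gamma\in\Gamma$ gives the automorphism $(\omega,\chi)\mapsto(\gamma\omega,\chi\circ\gamma^{-1})$. For $\alpha,\beta\in\Omega$, we get another automorphism by changing the value $\chi(\beta)$ in all vertices $(\alpha,\chi)$ and, if $\alpha\neq\beta$, the value $\chi(\alpha)$ in all vertices $(\beta,\chi)$. For fixed $\alpha$, the automorphisms of this second kind generate a group which is transitive on the vertices $(\alpha,\chi)$. So $Y$ is vertex-transitive.

Finally, order $V(M)$ linearly. For $u\in V(M)$, put $\chi_u(\omega)=1$ if $\omega$ is a neighbor of $u$ in $M$ with $\omega<u$, and $\chi_u(\omega)=0$ otherwise. Then $\chi_u(v)+\chi_v(u)=1$ exactly when $u\sim v$ in $M$. By (M1) and (M2), the map $u\mapsto(u,\chi_u)$ embeds $M$ as an induced subgraph.
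\end{proof}

\section{An s-collapsible full marked graph}\label{sec_reduction}

\subsection{Reachable graphs}

We consider marked graphs up to isomorphisms preserving labels and marks. A marked graph is \emph{reachable} if some full marked graph s-collapses onto it. The deletion of an s-dismantlable vertex preserves reachability. Our aim is to reach a point, and we first show that certain other moves are allowed. The first of them comes from a switching argument like that of \cite[Lemma 1.4]{bfj}.

\begin{lemma}\label{copy}
Let $v'$ be a vertex of a marked graph $M'$, dominated by a vertex $v$ with the same label. If $M=M'\setminus v'$ is reachable, so is $M'$.
\end{lemma}

\begin{proof}
Let $W\red M$ with $W$ full. Add $v'$ to $W$, joining it to its neighbors in $M'$ and to the vertices of $W\setminus M$ compatible with it. We get a full marked graph $W'$ in which $v$ still dominates $v'$. Delete the vertices of $W\setminus M$ in the same order as before. The neighborhood of each of them gains at most the vertex $v'$. If it does, it also contains $v$, so it dismantles onto the former neighborhood. Hence $W'\red M'$.
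\end{proof}

\begin{lemma}\label{moves}
Let $v$ be a vertex of a reachable graph $M$. Each of the following operations gives a reachable graph:

1. the deletion of the edges $vu$ for $u\in U\setminus\{u_0\}$, if $U$ shrinks to $u_0$ at $v$ and all the edges from $v$ to $U$ are optional;

2. the deletion of an optional edge $vu$ whose opposite label occurs in $M$.
\end{lemma}

\begin{proof}
1. Add the new vertices of Lemma \ref{shrink} one at a time, with the label and the mark of $v$. Each is dominated by $v$. The graphs obtained are marked graphs, because no vertex of $U$ is compatible with $v$. We conclude by Lemmas \ref{copy} and \ref{shrink}.

2. By Lemma \ref{copy}, we may add a vertex $v'$ with the label and the mark of $v$, adjacent to $N[v]\setminus\{u\}$. In $N(v)$, the vertex $u$ is dominated by Lemma \ref{opposite}, and its deletion leaves a cone on $v'$. So we may delete $v$.
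\end{proof}

\subsection{Reduction to a point}

\begin{proposition}\label{point}
There is an s-collapsible full marked graph.
\end{proposition}

\begin{proof}
Let $M_0$ have the six classes of vertices below. Each class has one vertex for each label of the indicated form, with $x,y,z$ ranging over $V(X)$.
$$\begin{array}{c|cccccc}
\text{class}&A&B&A^*&B^*&C_2&C_3\\ \hline
\text{label}&(x,y,\bl)&(x,\bl,z)&(x,p,\bl)&(x,\bl,p)&(\bl,y,z)&(\bl,y,z)\\
\text{mark}&1&1&2&3&2&3
\end{array}$$
The edges are those required by (M1), all the edges between $A^*$ and $C_2$, and all the edges between $B^*$ and $C_3$. This is a full marked graph, so it is reachable. We go from $M_0$ to a point through reachable graphs.

\medskip
\noindent\emph{First step: deletion of $A$ and $B$.}
We delete the vertices of $A\cup B$ in any order. By the symmetry exchanging $2$ and $3$, it is enough to treat a vertex $a\in A$, with label $(x,y,\bl)$. It lies on no optional edge. So, for each of its neighbors $t$, we have $t_1\approx x$ and $t_2\approx y$ whenever these coordinates are defined.

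Let $L\subseteq N(a)$ be the set of vertices of $C_3$ with second coordinate $y$. Let $w\in N(a)\setminus L$ belong to $B\cup C_2\cup C_3$, and let $w'$ be the vertex of $L$ with $w'_3=w_3$. Then $w'\sim w$, and we claim that $w'$ dominates $w$ in $N(a)$. Let $t\in N(a)$ be adjacent to $w$. If $t\in B^*$, then $t\sim w'$ by construction. Otherwise neither $t$ nor $w$ is in $B^*$, so $t_3\approx w_3$ if $t_3$ is defined. Since also $t_2\approx y$ if $t_2$ is defined, $t$ is compatible with $w'$. This proves the claim.

Thus $N(a)$ dismantles onto $N(a)\cap(A\cup A^*\cup B^*\cup L)$. This is a cone on the vertex $(x,\bl,p)$ of $B^*$, so $a$ is s-dismantlable.

\medskip
\noindent\emph{Second step: deletion of the optional edges between $A^*$ and $C_2$.}
A \emph{line} is the set of vertices of $C_2$, or of $C_3$, with a given second coordinate. Each vertex of $A^*$ is adjacent to all or to none of the vertices of each line. We preserve this property by deleting together all the edges between one vertex and one line.

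Let $v\in A^*$ have label $(x,p,\bl)$. Let $U\subseteq C_2$ be a line, with second coordinate $y\not\approx p$, which is still joined to $v$. We identify $U$ with $X$ by the third coordinate, and we show that the collapse of Proposition \ref{seed} shrinks $U$ to $p$ at $v$.

Put $F=N(v)\setminus U$. Let $(\tau,\sigma)$ be one of the elementary collapses, fix $z\in\tau$, and let $w\in F_\tau\setminus F_\sigma$. As $w$ is adjacent to some but not all vertices of $U$, it is not in $A^*$. The neighbors in $U$ of a vertex of $B^*$ form the set $N[p]$ of $X$, so $w\notin B^*$ by assertion 2 of Proposition \ref{seed}. Hence $w$ lies in a line $L\neq U$, and $w_2\approx y$, $w_3\approx z$. Since $v\sim w$, we have $L\subseteq F$. Let $w'$ be the vertex of $L$ with $w'_3=z$. Then $w'\in F_\sigma$ and $w'\sim w$.

The vertex $w'$ dominates $w$ in $F_\tau$. Indeed, let $t\in F_\tau$ be adjacent to $w$. If $t\in A^*$, it is adjacent to all of $L$. Otherwise $t\in B^*\cup C_2\cup C_3$. As $t$ is adjacent to the vertex $(\bl,y,z)$ of $C_2$, we have $t_3\approx z$ by $(\dagger)$. If $t_2$ is defined, then $t$ and $w$ have the same support, so $t_2\approx w_2=w'_2$. Thus $t$ is compatible with $w'$.

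So $F_\tau$ dismantles onto $F_\sigma$. By assertion 1 of Lemma \ref{moves}, we may delete all the edges from $v$ to $U$ except the one ending at $(\bl,y,p)$. The label opposite to this last edge is $(x,\bl,p)$, which occurs in $B^*$. We delete it by assertion 2.

\medskip
\noindent\emph{Third step: deletion of $C_2$ and $A^*$.}
A vertex of $C_2$ now lies on no optional edge, so it is dominated by the vertex of $C_3$ with the same label. Once $C_2$ is deleted, the vertex $(x,p,\bl)$ of $A^*$ is dominated by the vertex $(x,\bl,p)$ of $B^*$. We have reached the join of $B^*\cong X$ and $C_3\cong X\boxtimes X$.

\medskip
\noindent\emph{Fourth step: reduction of $C_3$.}
We first observe that if $C\subseteq C_3$ and $B^*\cup C$ is reachable, then we may delete any $v\in C$ with $v_3\not\approx p$. Indeed, the edges from $v$ to $U=B^*$ are optional, $\Delta(U)$ is collapsible, and $F_\tau=N(v)\cap C$ for all $\tau$. By Lemma \ref{moves}, we may keep only one of these edges, say $vu_0$. Then $v$ is dominated by $u_0$.

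In this way we delete the vertices of $C_3$ whose third coordinate is outside $N[p]\cup\{r\}$. Next we follow the dismantling of $N[p]\cup\{r\}$ onto $\{r\}$: when $z$ is dominated by $z'$, each vertex $(\bl,y,z)$ is dominated by $(\bl,y,z')$. The remaining vertices of $C_3$ have third coordinate $r\not\approx p$. By the observation, we may delete all of them but one. We are left with a cone, which dismantles onto a point.

A point is therefore reachable, which is the assertion.
\end{proof}

\section{Relation with the evasiveness conjecture}\label{sec_main}

\subsection{s-collapsible Cayley graphs}

\begin{theorem}\label{main}
There is a finite Cayley graph which is s-collapsible and not complete. Its flag complex is vertex-transitive and non-evasive, and it is not a simplex.
\end{theorem}

\begin{proof}
Let $M$ be given by Proposition \ref{point}, and let $Y\supseteq M$ be the vertex-transitive marked graph of Proposition \ref{transitive}. By Proposition \ref{onto}, we have $Y\red M\red pt$. By (M2), vertices with labels $(p,p,\bl)$ and $(r,p,\bl)$ are not adjacent, so $Y$ is not complete.

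We pass to a Cayley graph as in \cite{sab}. Fix $y\in Y$ and, for $g,h\in{\rm Aut}(Y)$, put $g\approx h$ if $gy\approx hy$. This defines a Cayley graph of ${\rm Aut}(Y)$ isomorphic to $Y\boxtimes K_m$, where $m$ is the order of the stabilizer of $y$. It is not complete, and it dismantles onto $Y$.
\end{proof}

By \cite[Lemma 1.4 and Theorem 2.10]{bfj}, if $\Delta(G)$ has the simple-homotopy type of a point, then $G\expa W\red pt$ for some graph $W$. It turns out that $W$ can always be taken vertex-transitive.

\begin{theorem}\label{universal}
Let $G$ be a graph. The complex $\Delta(G)$ is contractible if, and only if, there is a finite Cayley graph $W$ such that $G\expa W\red pt$.
\end{theorem}

\begin{proof}
The condition is sufficient because s-collapses induce collapses of flag complexes.

Conversely, let $Y$ be a Cayley graph given by Theorem \ref{main}. In an s-collapse of $Y$ to a point, the last non-complete graph consists of a clique and a vertex $g$, which has a neighbor $c$ and a non-neighbor $c'$ in this clique. It is a cone on $c$, so it dismantles onto $\{g,c,c'\}$. Thus $Y\red P$, where $P$ is the path with consecutive vertices $-1,0,1$. By Lemma \ref{product}, the strong powers satisfy $Y^m\red P^m$ for all $m\geq1$. The graph $Y^m$ is a Cayley graph, and $P^m$ is a cone on the origin. In particular $Y^m\red pt$.

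By Proposition \ref{cone}, $pt*H\red G$ for some $H$. Take $m=|V(H)|$ and index the coordinates of $P^m$ by $V(H)$. Send $x\in H$ to the point whose coordinate $h$ is $1$ if $x=h$, is $0$ if $x\sim h$, and is $-1$ otherwise. This embeds $H$ as an induced subgraph of $P^m$ avoiding the origin. So $P^m$ dismantles onto $pt*H$, and $W=Y^m$ s-collapses onto $G$.
\end{proof}

\subsection{Boolean functions}

For a Boolean function $f$, let $D(f)$ be the least number of variables that a deterministic algorithm must read, in the worst case, to compute $f$. The evasiveness conjecture predicts that $D(f)=n$ if $f$ is non-constant, monotone and invariant under a transitive group of permutations of its $n$ variables. Its weak form (\cite{kul}) predicts that $D(f)\geq n^{1-o(1)}$. For graph properties on at least five vertices the group is even primitive, but primitivity does not save the conjecture.

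\begin{corollary}\label{boolean}
There is $\varepsilon>0$ such that each of the following exists for infinitely many $n$:

1. a non-constant disjunction $f$ of terms $x_i\wedge x_j$ in $n$ variables, invariant under a transitive group, with $D(f)\leq(1-\varepsilon)n$;

2. a non-constant monotone function $f$ of $n$ variables, invariant under a primitive group, with $D(f)\leq n^{1-\varepsilon}$.
\end{corollary}

\begin{proof}
Take the graph of Theorem \ref{main}, a Cayley graph of a group $\Gamma$ of order $\nu$. Let $f_1$ be the disjunction of the terms $x_g\wedge x_h$ with $g\not\approx h$. It vanishes exactly on the cliques, so it is non-constant, $\Gamma$-invariant, and $D(f_1)\leq\nu-1$.

1. The disjunction of $m$ copies of $f_1$ in disjoint sets of variables has $m\nu$ variables, and at most $m(\nu-1)$ of them need to be read.

2. Define $f_m$ by substituting $\nu$ disjoint copies of $f_{m-1}$ for the variables of $f_1$. It is monotone, non-constant and invariant under the regular action of $\Gamma^m$, and $D(f_m)\leq(\nu-1)^m$.

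Embed $\Gamma$ in a non-abelian finite simple group $T$, and let $k$ be a prime. The group $\Lambda=T^k\rtimes\mathbb Z/k$ acts on the set of the $n=|T|^{k-1}$ cosets of the diagonal in $T^k$. This action of diagonal type is primitive, because $\mathbb Z/k$ permutes the $k$ factors primitively (\cite[Theorem 4.5A]{dm}). The subgroup $\Gamma^{k-1}\times\{1\}$ acts freely. Place $f_{k-1}$ on one of its orbits, and let $f$ be the disjunction of all the $\Lambda$-translates of this function. Then $f$ is monotone, non-constant and $\Lambda$-invariant. There are at most $k|T|^k/\nu^{k-1}$ distinct translates, so
$$D(f)\leq k\,|T|\,(1-1/\nu)^{k-1}\,n.$$
If $|T|^{\varepsilon}<\nu/(\nu-1)$, this is at most $n^{1-\varepsilon}$ for all large primes $k$.
\end{proof}

Theorem \ref{universal} shows that every graph with the s-homotopy type of a point is an s-collapse of a Cayley graph. Much less is known for the other types. Adamaszek (\cite{ada}) proved that every finite connected complex is, up to homotopy, a wedge summand of the flag complex of a Cayley graph. We do not know whether the other summands can be avoided.

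\vspace{2mm}
\noindent{\bf Question:} \emph{Is every connected graph an s-collapse of a finite vertex-transitive graph?}

\end{document}
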